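# Waring's problem for multiplicative semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a multiplicative semigroup generated by pairwise coprime integers is an additive basis of finite order if and only if it has at least $x^\delta$ elements up to $x$, for some $\delta>0$ and all large $x$. The number of summands needed for large integers exceeds the number forced by congruences by at most a quantity depending only on $\delta$. In particular, this determines all sets of primes $\mathcal P$ for which Waring's problem can be solved in integers composed of primes from $\mathcal P$. For arbitrary semigroups we prove a local–global criterion.

**Contents**

Introduction
1. Detailed statement of results
2. Long arithmetic progressions
3. Sums in short intervals
4. Sums in residue classes
5. Proofs of Theorems 1 and 2

References

## Introduction

In 1909, Hilbert [11] proved that for each $k$, every positive integer is a sum of a bounded number of $k$-th powers. About twenty years later, Schnirelmann proved the same for the primes together with $1$. Thus the semigroup generated by the numbers $p^k$ is an additive basis, and so is any semigroup containing all the primes. It is natural to ask which multiplicative semigroups have this property.

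By a *semigroup* we mean a set $S$ of positive integers which contains $1$ and is closed under multiplication. Let $S(x)$ be its counting function, and let $\Sigma_h$ be the set of sums of at most $h$ elements of $S$. We use three invariants:

- $G(S)$ is the least $h$ such that $\Sigma_h$ contains all large integers;
- $\Gamma(S)$ is the least $h$ such that $\Sigma_h$ meets every residue class to every modulus;
- $\delta(S)=\liminf_{x\to\infty}\log S(x)/\log x$.

We call $S$ a *basis* if $G(S)<\infty$. Since $1\in S$, this means that some $\Sigma_h$ contains every positive integer. The definitions and a count of the available sums give
$$G(S)\ge \max\big(\Gamma(S),\,1/\delta(S)\big).\tag{1}$$

Upper bounds are known for special sets. For the $k$-th powers, bounds linear in $k$ were obtained recently; see Chow–Dietmann [6] and Davidson [7]. Sums of integers without large prime factors, and of their powers, were studied by Lagarias–Soundararajan [13], Harper [10] and Drappeau–Shao [8]. These works use the circle method, and they rely on detailed information about the distribution of the set. Sets of primes of positive relative density can be treated by sieve methods, as in Ramaré–Ruzsa [15]. As far as we know, no earlier result applies to the integers composed of an arbitrary set of primes having $x^{\delta}$ elements up to $x$, even when $\delta$ is close to $1$.

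In some other rings, size is known to be enough. A subgroup of $\mathbb F_p^*$ with at least $p^\delta$ elements is a basis of $\mathbb F_p$ of bounded order (see Bourgain–Glibichuk–Konyagin [5]). A Borel subring of $\mathbb R$ of positive Hausdorff dimension is all of $\mathbb R$ (Edgar–Miller [9], Bourgain [1]).

We show that size is also enough in the integers, for every semigroup generated by pairwise coprime numbers. If $\delta(S)>\delta>0$, then Theorem 1 below gives
$$\Gamma(S)\le G(S)\le \Gamma(S)+h(\delta)<\infty.\tag{2}$$
So the two quantities in (1) also control $G(S)$ from above. Nothing is assumed about the distribution of the generators in intervals or in progressions.

Given a set of primes $\mathcal P$, call $n$ a $\mathcal P$-integer if all its prime factors lie in $\mathcal P$.

**Corollary 1.** *Let $\mathcal P$ be any set of primes and let $k\ge1$. The following are equivalent.*

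(a) *Every positive integer is a sum of a bounded number of $k$-th powers of $\mathcal P$-integers.*

(b) *For some $\delta>0$ and all large $x$, there are at least $x^\delta$ $\mathcal P$-integers up to $x$.*

(c) *For some $\sigma>0$ and all large $x$, we have $\sum_{p\in\mathcal P,\ p\le x}p^{-\sigma}\gg\log x$.*

These conditions hold whenever $\mathcal P$ has at least $x^\epsilon$ elements up to $x$ for all large $x$. They also hold for some very irregular sets. For example, let $\mathcal P$ consist of the primes in the intervals $[y_i,2y_i]$, where $y_1$ is large and $y_{i+1}=\exp(\sqrt{y_i})$. Then (c) holds with $\sigma=1/3$, although for arbitrarily large $x$ this set has only $O(\log^2x)$ elements up to $x$.

In the absence of congruence obstructions, the number of summands is bounded in terms of the exponent alone.

**Corollary 2.** *Let $S$ be generated by pairwise coprime integers, with $\delta(S)>\delta>0$. If $S$ meets every reduced residue class to every modulus, then $G(S)\le h(\delta)+3$.*

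The proofs use two exponential sum estimates of Bourgain, quoted below as Theorems A and B. We do not compute $h(\delta)$. The value given by our method is very large, and for the full set of $k$-th powers it is far from the known bounds.

## 1. Detailed statement of results

Our basic hypothesis is that, for some $0<\delta\le1$,
$$S(x)\ge x^\delta\quad\text{for all sufficiently large }x.\tag{1.1}$$

**Theorem 1.** *For every $0<\delta\le 1$ there is an integer $h(\delta)$ with the following property. If $S$ is generated by pairwise coprime integers and satisfies (1.1), then $\Gamma(S)$ is finite and*
$$\Gamma(S)\le G(S)\le\Gamma(S)+h(\delta).$$
*Consequently, a semigroup generated by pairwise coprime integers is a basis if and only if $\delta(S)>0$.*

The term $\Gamma(S)$ cannot be bounded in terms of $\delta$. Indeed, the semigroup generated by the primes $p\equiv1\pmod Q$ has $\delta(S)=1$ and $\Gamma(S)\ge Q-1$.

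Some hypothesis on the generators is also needed. Consider
$$S=\{2^am:\ a\ge 0,\ m\text{ odd},\ 1\le m\le2^a\}.$$
This is a semigroup with $S(x)\gg\sqrt x$. Given at most $h$ of its elements, there is some $b\in\{h,4h,\dots,4^hh\}$ such that none of their exponents $a$ lies in $[b,4b)$. Their sum is then congruent modulo $2^{4b}$ to an integer in $[0,h4^{b-1}]$. Hence it cannot equal $2^n-1$ when $n$ is large, and $S$ is not a basis.

The obstruction in this example is local. The next theorem shows that this is always so, provided that we keep track of the size of the local solutions.

**Theorem 2.** *An arbitrary semigroup $S$ is a basis if and only if there exist $h$ and $C\ge1$ such that*
$$\text{every residue class modulo every }q\text{ contains an element of }\Sigma_h\text{ of size }O(q^C).\tag{1.2}$$
*If (1.1) and (1.2) hold, then $G(S)\le h+h'$, where $h'$ depends only on $\delta$ and $C$.*

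To represent a large integer $N$, we first find in a bounded sumset of $S$ a long arithmetic progression with a fairly small difference $q$. We have no control over the arithmetic nature of $q$. We then subtract from $N$ one sum which brings it into the range of the progression, and a second, much smaller sum which brings it into the right class modulo $q$. The three steps are given by the following results.

**Theorem 3.** *Let $S$ be a semigroup satisfying (1.1). There are positive constants $h_1,c_1,C_1$, depending only on $\delta$, such that for every large $X$ there exist positive integers $M,q\le X^{C_1}$ with*
$$M+qt\in\Sigma_{h_1}\quad\text{for all integers }0\le t\le X^{c_1}.$$

**Theorem 4.** *Let $S$ be a semigroup satisfying (1.1). There are constants $h_2$ and $0<c_2\le1/2$, depending only on $\delta$, such that every large real number $x$ lies within $x^{1-c_2}$ of an element of $\Sigma_{h_2}$.*

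**Theorem 5.** *Let $S$ be generated by pairwise coprime integers and satisfy (1.1). There are constants $h_3$ and $C_3\ge 1$, depending only on $\delta$, and a positive integer $D=D(S)$, with the following property. For each $q\ge1$ there is an integer $r$ such that every class $c \bmod q$ with $c\equiv r \pmod{(q,D)}$ contains an element of $\Sigma_{h_3}$ of size $O(q^{C_3})$.*

In Theorems 4 and 5, a bounded number of summands must control an unbounded number of scales. We achieve this with a single random element of $S$, built as a product of independent factors attached to the scales
$$x_j:=2^{2^j}.$$
For a given frequency, the factors at one scale produce cancellation. We then have to check that the factors at the other scales do not destroy it.

We write $e(x)=e^{2\pi ix}$. Unless stated otherwise, implied constants and the meaning of "large" may depend on $S$ and $\delta$.

## 2. Long arithmetic progressions

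In this section $kA$ denotes the $k$-fold sumset of $A$. We adapt to the integers the method used by Edgar and Miller [9] for Borel subrings of $\mathbb R$. A generic linear combination of a set is large, and its coefficients can then be eliminated one at a time.

We begin with a standard consequence of Kneser's theorem.

**Lemma 2.1.** *Let $A$ be a set of integers in an interval of length $L$, with $|A|\ge\max(2,\beta L)$ for some $\beta>0$. Put $k=\lceil4/\beta\rceil$. Then there is an integer $d\ge1$ such that $dt\in kA-kA$ for all integers $0\le t\le|A|-2$.*

*Proof.* We may assume that $\min A=0$. Let $\ell=\max A$ and $d=\gcd A$, so that $\ell/d\ge|A|-1$. The image $E$ of $A$ in the group $H=d\mathbb Z/\ell\mathbb Z$ contains $0$ and generates $H$. Moreover $|E|=|A|-1\ge\beta|H|/2$.

Let $K$ be the stabilizer of $kE$. If $K\ne H$, then $|E+K|\ge2|K|$, and Kneser's theorem [12] gives
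$$|kE|\ge k|E+K|-(k-1)|K|>k|E|/2\ge|H|,$$
which is absurd. Hence $kE=H$.

Therefore, for $0\le t<\ell/d$ we can write $dt=a_1+\dots+a_k-i\ell$ with $a_1,\dots,a_k\in A$ and $0\le i\le k$. Since $0,\ell\in A$, the lemma follows. ∎

The next lemma is a discrete form of the energy argument for Marstrand's projection theorem.

**Lemma 2.2.** *Let $0<\sigma\le1/2$ and $n=\lceil3/\sigma\rceil$. There is $k=k(\sigma)$ such that the following holds when $X$ is large in terms of $\sigma$. If $B\subset[1,X]$ is a set of at least $X^{2\sigma}$ integers, then there are integers $\xi_1,\dots,\xi_n$ and $q\ge1$ with*
$$qt\in\xi_1(kB-kB)+\dots+\xi_n(kB-kB)\quad\text{for all integers }0\le t\le X^\sigma.$$

*Proof.* In this proof, implied constants depend only on $\sigma$. Choose a finite arithmetic progression of integers $P=\{a+bj:0\le j<L\}$, with $b\ge1$, which maximizes $|B\cap P|/|P|^\sigma$. Comparison with the integers in $[1,X]$ shows that the maximum is at least $X^\sigma$. In particular $L\ge X^\sigma$.

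Put $E=\{0\le j<L: a+bj\in B\}$. By maximality,
$$|E\cap Q|\le(|Q|/L)^\sigma|E|\quad\text{for every finite arithmetic progression }Q.\tag{2.1}$$
Let $\mathbf u,\mathbf u'$ be independent and uniform in $E^n$, and put $\mathbf w=\mathbf u-\mathbf u'$. By (2.1), $\mathbb P(\mathbf w=0)\le L^{-3}$.

Suppose that $\mathbf w\ne0$. Let $g$ be the gcd of its coordinates, and let $W=\max_j|w_j|/g<L$. Say the maximum is attained at $j=1$. A solution of $\boldsymbol\xi\cdot\mathbf w=0$ is determined by $(\xi_2,\dots,\xi_n)$, and this vector lies in one of $W^{n-2}$ classes modulo $W$. Hence the proportion of $\boldsymbol\xi\in\{1,\dots,L\}^n$ with $\boldsymbol\xi\cdot\mathbf w=0$ is at most
$$L^{-n}W^{n-2}(2L/W)^{n-1}=\frac{2^{n-1}}{LW}.$$

Now fix $g\ge1$ and $i\ge0$. Consider the event that the gcd is $g$ and that $2^{-i-1}L<\max_j|w_j|\le2^{-i}L$. This event is empty unless $2^ig\le L$. Given $\mathbf u'$, it confines each $u_j$ to a progression with at most $3L/(2^ig)$ terms. By (2.1) its probability is at most $27/(2^ig)^3$. On this event $1/W\le2^{i+1}g/L$.

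Averaging over $\boldsymbol\xi$, we find some $\boldsymbol\xi\in\{1,\dots,L\}^n$ for which
$$\mathbb P(\boldsymbol\xi\cdot\mathbf u=\boldsymbol\xi\cdot\mathbf u')\ll \frac1{L^3}+\frac1{L^2}\sum_{g\ge1}\sum_{i\ge0}\frac1{(2^ig)^2}\ll\frac1{L^2}.$$
By Cauchy's inequality, the set $A=\xi_1E+\dots+\xi_nE\subset[0,nL^2]$ has $\gg L^2$ elements. Lemma 2.1 gives $k\ll1$ and $d\ge1$ such that $dt\in\sum_j\xi_j(kE-kE)$ for $0\le t\le X^\sigma$. Since $b(kE-kE)\subset kB-kB$, we may take $q=bd$. ∎

Given a set of integers $B$, let $R_m$ be the set of sums of at most $m$ terms of the form $\pm b_1\cdots b_j$, with $0\le j\le m$ and $b_1,\dots,b_j\in B$. Then
$$R_m\pm R_l\subset R_{m+l},\qquad R_mR_l\subset R_{2ml},\qquad kB-kB\subset R_{2k}.$$

**Lemma 2.3.** *Let $T\ge1$, $q\ne0$ and $\xi_1,\dots,\xi_n$ be integers. Suppose that $qt\in\xi_1R_m+\dots+\xi_nR_m$ for $t=0,1,\dots,T$. Then there is an integer $q'\ge1$ with $q't\in R_{m'}$ for $t=0,1,\dots,T$, where $m'$ depends only on $m$ and $n$.*

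*Proof.* We use induction on $n$. Choose vectors $\mathbf r(t)\in R_m^{\,n}$ with $\boldsymbol\xi\cdot\mathbf r(t)=qt$ and $\mathbf r(0)=0$.

Suppose first that $\mathbf r(t+1)=\mathbf r(t)+\mathbf r(1)$ for all $0\le t<T$. Then $\mathbf r(t)=t\,\mathbf r(1)$, and we take for $q'$ the absolute value of a nonzero coordinate of $\mathbf r(1)$. This case always occurs when $n=1$.

Otherwise, some vector $\mathbf w=\mathbf r(t+1)-\mathbf r(t)-\mathbf r(1)$ is nonzero, say with $w_n\ne0$. It lies in $R_{3m}^{\,n}$ and satisfies $\boldsymbol\xi\cdot\mathbf w=0$. For $t=0,1,\dots,T$ we therefore have
$$w_nqt=\sum_{i=1}^{n-1}\xi_i\big(w_nr_i(t)-w_ir_n(t)\big)\in\xi_1R_{12m^2}+\dots+\xi_{n-1}R_{12m^2}.$$
The induction hypothesis completes the proof. ∎

It remains to remove the minus signs.

*Proof of Theorem 3.* Let $\nu=\lceil2/\delta\rceil$. By the pigeonhole principle, some integer $V\le\nu X$ has at least $S(X)^\nu/(\nu X)$ representations as an ordered sum of $\nu$ elements of $S\cap[1,X]$. Let $B$ be the set of elements which occur in these representations. For large $X$,
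$$|B|\ge S(X)(\nu X)^{-1/\nu}\ge X^{\delta/3}.$$
By Lemmas 2.2 and 2.3, there are $m=m(\delta)$ and $q\ge1$ such that $qt\in R_m$ for $0\le t\le X^{\delta/6}$. In particular $q\le mX^m$.

Let $b_1,\dots,b_j\in B$. For each $i$, write $V$ as a sum of $\nu$ elements of $S$, one of which is $b_i$. Multiplying these expressions gives $V^j$ as a sum of $\nu^j$ elements of $S$, one of which is $b_1\cdots b_j$.

Put $U=1+V+\dots+V^m$. It follows that $U$ and $U\pm b_1\cdots b_j$ belong to $\Sigma_{\nu^{m+1}}$ whenever $0\le j\le m$. Therefore
$$mU+R_m\subset\Sigma_{m\nu^{m+1}}.$$
The theorem follows with $M=mU$, $c_1=\delta/6$ and $C_1=m+1$. ∎

## 3. Sums in short intervals

We use the following theorem of Bourgain [3]; see also [14, Theorem 1.1].

**Theorem A (Bourgain).** *For every $s>0$ there exist $0<\epsilon<1$ and $n\ge1$ such that the following holds when $|t|$ is large in terms of $s$. Let $\mu$ be a probability measure on $[-1,1]$ with $\mu([a-r,a+r])<r^s$ for all $a$ and all $|t|^{-1}\le r\le|t|^{-\epsilon}$. Then*
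$$\left|\int e(ty_1\cdots y_n)\,d\mu(y_1)\cdots d\mu(y_n)\right|\le|t|^{-\epsilon}.$$

In this section, $\epsilon$ and $n$ are those given by Theorem A for $s=\delta/10$. We put $L=\lceil16/\epsilon\rceil$ and $K=nL$.

The interval $[1,x_j]$ is covered by at most $4^j$ intervals of the form $(Y\exp(-2^{-j}),Y]$ with $1\le Y\le x_j$. By (1.1), there is $j_0$ such that for each $j\ge j_0$ we can choose $Y_j\le x_j$ and a set
$$B_j\subset S\cap\big(Y_j\exp(-2^{-j}),\,Y_j\big]\quad\text{with}\quad|B_j|\ge x_j^{2\delta/3}.$$
We also take $j_0$ so large that $K2^{1-j_0}\le\log2$.

Let $b_{j,i}$, for $j_0\le j\le J$ and $1\le i\le K$, be independent, with $b_{j,i}$ uniform in $B_j$. Define
$$Y=\prod_{j=j_0}^JY_j^K\le x_J^{2K},\qquad \zeta=\prod_{j=j_0}^J\prod_{i=1}^K\frac{b_{j,i}}{Y_j}.$$
Then $Y\zeta\in S$. Moreover $\zeta$ and all its subproducts lie in $[1/2,1]$.

**Lemma 3.1.** *Uniformly for $J\ge j_0$ and $1\le|t|\le x_J$, we have $|\mathbb E\,e(t\zeta)|\ll|t|^{-\epsilon}$.*

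*Proof.* We may assume that $|t|$ is large. Choose $j$ with $x_j\le|t|^{\epsilon/8}<x_j^2$, and write $x=x_j$. Then $j_0\le j\le J$ and $x$ is large.

Condition on all variables whose first index is not $j$. The expectation becomes $\mathbb E\,e(t'\eta_1\cdots\eta_n)$, where $|t|/2\le|t'|\le|t|$ and the $\eta_i$ are independent copies of
$$\eta=b_{j,1}\cdots b_{j,L}/Y_j^L.$$
We check the hypothesis of Theorem A for the law of $\eta$.

Let $|t'|^{-1}\le r\le|t'|^{-\epsilon}$, so that $x^7\le1/r\le x^L$. Put $l=\lfloor\log(1/r)/(2\log x)\rfloor$. Then
$$1\le l\le L\qquad\text{and}\qquad r^{-1/4}\le x^l\le r^{-1/2}.$$
Given $b_{j,l+1},\dots,b_{j,L}$, the condition $|\eta-a|\le r$ confines the integer $b_{j,1}\cdots b_{j,l}$ to an interval of length at most $4rx^l<1$. It therefore determines this integer.

By the divisor bound, an integer up to $x^L$ has at most $x^{\delta/6}$ factorizations into $l$ factors. Hence
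$$\mathbb P(|\eta-a|\le r)\le x^{\delta/6}|B_j|^{-l}\le x^{-\delta l/2}\le r^{\delta/8}<r^{\delta/10}.$$
Theorem A now gives the result. ∎

*Proof of Theorem 4.* Let $h=\lceil3/\epsilon\rceil\ge3$, and let $Z$ be the sum of $h$ independent copies of $\zeta$. Then $Z\in[h/2,h]$ and $YZ\in\Sigma_h$. Write $X=x_J$, and consider the Fejér kernel
$$F(v)=\frac{\sin^2(\pi Xv)}{\pi^2Xv^2}=\int_{-X}^X\Big(1-\frac{|t|}X\Big)e(tv)\,dt.$$
Put $f(v)=\mathbb E\,F(Z-v)$.

By Lemma 3.1, $|\mathbb E\,e(tZ)|\ll(1+|t|)^{-3}$ for $|t|\le X$. Hence $f'(v)\ll1$, uniformly in $v$ and $J$. We also have $\int_{-1}^{h+1}f(v)\,dv\ge1/2$. Consequently there is a constant $c>0$, independent of $J$, and an interval $I$ of length $c$ on which $f\ge c$.

Since $F(v)\le1/(Xv^2)$, it follows that
$$\text{every }v\in I\text{ lies within }(cX)^{-1/2}\text{ of a value taken by }Z.\tag{3.1}$$
In particular $I\subset[1,h+1]$ when $J$ is large.

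Now let $x$ be large, and take the largest $J$ with $x_J^{4K}\le x$. Then $Y\le x^{1/2}$ and $X>x^{1/(8K)}$.

By (1.1), $S$ contains two multiplicatively independent integers $g_1,g_2>1$. The positive multiples of $\log g_1$ are dense modulo $\log g_2$, so the ratio of consecutive elements of $S$ tends to $1$. Since $x/Y\ge x^{1/2}$, there is therefore some $u\in S$ with $x/(uY)\in I$.

By (3.1), some value of $uYZ$, which is an element of $\Sigma_h$, differs from $x$ by at most
$$uY(cX)^{-1/2}\ll x^{1-1/(16K)}.$$
This proves the theorem with $h_2=h$ and $c_2=1/(20K)$. ∎

## 4. Sums in residue classes

The main input here is Bourgain's estimate for an arbitrary modulus [2], which we quote in the form given in [4, Lemma 1].

**Theorem B (Bourgain).** *For every $\gamma>0$ there exist $0<\epsilon<1$, $\tau>0$ and $k\ge1$ with the following property. Let $d\ge2$, and let $A_1,\dots,A_k\subset\mathbb Z/d\mathbb Z$ satisfy $|A_i|>d^\gamma$. Suppose that for each divisor $m>d^\epsilon$ of $d$, every class modulo $m$ contains fewer than $m^{-\gamma}|A_i|$ elements of $A_i$. Then, for $(a,d)=1$,*
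$$\Big|\sum_{y_1\in A_1}\cdots\sum_{y_k\in A_k}e(ay_1\cdots y_k/d)\Big|\ll_\gamma d^{-\tau}|A_1|\cdots|A_k|.$$

We need a version for random variables.

**Lemma 4.1.** *For every $0<\gamma<1$ there exist $0<\epsilon<1$, $\tau>0$ and $k\ge1$ with the following property. Let $d\ge 2$, and let $\eta_1,\dots,\eta_k$ be independent random integers such that*
$$\mathbb P(\eta_i\equiv r\bmod m)\le m^{-\gamma}$$
*for all $i$, all $r$, and all divisors $m>d^\epsilon$ of $d$. Then $|\mathbb E\,e(a\eta_1\cdots\eta_k/d)|\ll_\gamma d^{-\tau}$ for $(a,d)=1$.*

*Proof.* Let $\epsilon,\tau_0,k$ be given by Theorem B for $\gamma/2$, and put $\lambda=\gamma\epsilon/2$. The law $\mu_i$ of $\eta_i$ modulo $d$ can be written as
$$\mu_i=\int_0^1\mathbf 1_{A_i(t)}\,dt,\qquad A_i(t)=\{y:\mu_i(y)>t\}.$$
Call $t$ *good* for $i$ if $t|A_i(t)|\ge d^{-\lambda}$. The other values of $t$ contribute to $\mu_i$ a total mass of at most
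$$d\cdot d^{-2}+\int_{d^{-2}}^1d^{-\lambda}\frac{dt}t\ll_\gamma d^{-\lambda/2}.$$

Let $t$ be good, and let $m>d^\epsilon$ divide $d$. The number of elements of $A_i(t)$ in a class modulo $m$ is at most
$$m^{-\gamma}/t\le m^{-\gamma}d^\lambda|A_i(t)|<m^{-\gamma/2}|A_i(t)|.$$
The case $m=d$ shows that $|A_i(t)|>d^{\gamma/2}$. Thus Theorem B applies to $A_1(t_1),\dots,A_k(t_k)$ whenever all the $t_i$ are good. Integrating over the $t_i$ proves the lemma with $\tau=\min(\tau_0,\lambda/2)$. ∎

For the rest of this section, $S$ is generated by a set $\mathcal G$ of pairwise coprime integers greater than $1$. We first turn (1.1) into a statement about the generators.

**Lemma 4.2.** *If (1.1) holds, then with $\sigma=\delta/2$ we have*
$$\sum_{g\in\mathcal G,\ g\le x}g^{-\sigma}\gg\log x\quad\text{for all large }x.\tag{4.1}$$
*Conversely, suppose that (4.1) holds for some $\sigma>0$. Then $\delta(S)>0$, and for every large $x$ there is $z$ such that*
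$$\log x\ll z\le x\qquad\text{and}\qquad|\mathcal G\cap[z,2z)|\gg z^{\sigma/2}\log x.\tag{4.2}$$

*Proof.* By Rankin's trick,
$$x^\delta\le S(x)\le x^{\delta/2}\prod_{g\in\mathcal G,\ g\le x}(1-g^{-\delta/2})^{-1}.$$
Taking logarithms gives (4.1).

Now assume (4.1), and put $n(z)=|\mathcal G\cap[z,2z)|$. Summing over the powers of two $z\le x$, we have $\sum n(z)z^{-\sigma}\gg\log x$ and $\sum z^{-\sigma/2}\ll1$. Hence $n(z)\gg z^{\sigma/2}\log x$ for some such $z$. Since $n(z)\le z$, this proves (4.2).

Finally, let $\ell=\lfloor\log x/\log z\rfloor$, so that $x^{1/2}\le z^\ell\le x$. Products of $\ell$ generators from $[z,2z)$ are at most $x^2$, and such a product determines its factors up to order. Therefore
$$S(x^2)\ge(n(z)/\ell)^\ell\ge z^{\sigma\ell/4}\ge x^{\sigma/8}$$
for all large $x$. ∎

Assume (1.1) from now on, and put $\theta=\delta/8$. Let $\epsilon,\tau,k$ be given by Lemma 4.1 for $\gamma=\theta/20$. Put $L=\lceil8/\epsilon\rceil$ and $K=kL$. These constants depend only on $\delta$.

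Let $j_0$ be large. For $j\ge j_0$, let $z_j$ be given by (4.2) for $x=x_j$, and put
$$\mathcal G_j=\mathcal G\cap[z_j,2z_j),\qquad n_j=|\mathcal G_j|,\qquad\ell_j=\lfloor\log x_j/\log z_j\rfloor.$$
Then
$$z_j\gg2^j,\qquad\ell_j/n_j\ll z_j^{-2\theta},\qquad x_j^{1/2}\le z_j^{\ell_j}\le x_j.\tag{4.3}$$
A *$j$-block* is a product of $\ell_j$ independent uniform elements of $\mathcal G_j$. It is an element of $S$ of size at most $x_j^2$. The sets $\mathcal G_j$ need not be disjoint.

**Lemma 4.3.** *If $j_0$ is large enough, the following hold.*

(i) *For $j\ge j_0$ and $1\le l\le K$, a product of $l$ independent $j$-blocks takes each value with probability at most $x_j^{-\theta l/2}$.*

(ii) *Let $v$ be a finite product of independent blocks, with at most $K$ of them for each $j\ge j_0$. Then for every $m\ge1$,*
$$\mathbb P\big((v,m)>m^{1/2}\big)\le m^{-\theta/4}.$$

*Proof.* (i) A product of generators determines its factors up to order. By (4.3), the probability in question is at most
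$$\frac{(l\ell_j)!}{n_j^{l\ell_j}}\le\Big(\frac{K\ell_j}{n_j}\Big)^{l\ell_j}\le z_j^{-\theta l\ell_j}\le x_j^{-\theta l/2}.$$

(ii) Let $\omega(m)$ be the number of distinct prime factors of $m$. Since the generators are pairwise coprime, at most $\omega(m)$ of them share a factor with $m$. So for $g$ uniform in $\mathcal G_j$,
$$\mathbb E\,(g,m)^\theta\le1+\omega(m)(2z_j)^\theta/n_j.$$
Using the inequality $(ab,m)\le(a,m)(b,m)$, independence and (4.3), we obtain
$$\log\mathbb E\,(v,m)^\theta\le K\omega(m)\sum_{j\ge j_0}\frac{\ell_j(2z_j)^\theta}{n_j}\ll\omega(m)\,2^{-\theta j_0}.$$
The implied constant does not depend on $j_0$, and $2^{\omega(m)}\le m$. Hence $\mathbb E\,(v,m)^\theta\le m^{\theta/4}$ when $j_0$ is large. Markov's inequality finishes the proof. ∎

Fix such a $j_0$. For $J\ge j_0$, let $\xi_J$ be a product of independent blocks, $K$ of them for each $j_0\le j\le J$. Then $\xi_J\in S$ and $\xi_J\le x_J^{4K}$.

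**Lemma 4.4.** *Put $\tau'=\min(\theta/4,\tau/2)$. Uniformly for $J\ge j_0$, $1\le d\le x_J$ and $(a,d)=1$, we have*
$$|\mathbb E\,e(a\xi_J/d)|\ll d^{-\tau'}.$$

*Proof.* We may assume that $d$ is large. Choose $j$ with $x_j\le d^{\epsilon/16}<x_j^2$, and write $x=x_j$. Then $j_0\le j\le J$. Write
$$\xi_J=u\,\eta_1\cdots\eta_k,$$
where each $\eta_i$ is a product of $L$ of the $j$-blocks, and $u$ is the product of all the remaining blocks.

By Lemma 4.3(ii), we have $(u,d)\le d^{1/2}$ outside an event of probability at most $d^{-\theta/4}$. Fix such a $u$. Then $au/d$ has reduced denominator $d'\ge d^{1/2}$. We check the hypothesis of Lemma 4.1 for this modulus.

Let $m$ be a divisor of $d'$ with $m>d'^{\,\epsilon}$, so that $x^8<m<x^{32/\epsilon}$. Put $l=\lfloor\log m/(4\log x)\rfloor$. Then
$$1\le l\le L\qquad\text{and}\qquad m^{1/8}\le x^l\le m^{1/4}.$$
Write $\eta_i=v_1v_2$, where $v_1$ is the product of $l$ of its blocks. Thus $1\le v_1\le m^{1/2}$.

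Suppose that $v_2$ is given and that $(v_2,m)\le m^{1/2}$. The congruence $v_1v_2\equiv r\pmod m$ determines $v_1$ modulo $m/(v_2,m)\ge m^{1/2}$, and hence it determines $v_1$. The two parts of Lemma 4.3 therefore give
$$\mathbb P(\eta_i\equiv r\bmod m)\le m^{-\theta/4}+m^{-\theta/16}\le m^{-\theta/20},$$
since $m$ is large.

By Lemma 4.1, the conditional expectation of $e(a\xi_J/d)$ given $u$ is $O(d^{-\tau/2})$. The lemma follows. ∎

*Proof of Theorem 5.* Let $J\ge j_0$ be least such that $x_J\ge q$. Then $x_J\ll q^2$. Put $h_3=\lceil3/\tau'\rceil$, and let $Z$ be the sum of $h_3$ independent copies of $\xi_J$. Every value of $Z$ lies in $\Sigma_{h_3}$ and is $O(q^{8K})$.

By orthogonality,
$$q\,\mathbb P(Z\equiv c\bmod q)=\sum_{d\mid q}\ \sum_{\substack{a\bmod d\\(a,d)=1}}e(-ac/d)\,\mathbb E\,e(aZ/d).\tag{4.4}$$
By Lemma 4.4, the inner sum is $O(d^{-2})$. So there is an integer $D_0=D_0(S)$, independent of $q$, such that the terms with $d>D_0$ contribute at most $1/2$ in absolute value.

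Let $f(c)$ be the sum of the terms with $d\le D_0$, and put $D=D_0!$. The function $f$ is real, has period $(q,D)$, and has mean value $1$. Choose $r$ with $f(r)\ge1$. Then (4.4) is positive for every $c\equiv r\pmod{(q,D)}$. This proves the theorem with $C_3=8K$. ∎

## 5. Proofs of Theorems 1 and 2

*Proof of Theorem 2.* If $S$ is a basis, then (1.2) holds with $C=1$. Conversely, (1.2) implies that $(S(C_0q^C)+1)^h\ge q$ for some constant $C_0$ and all $q$. Hence (1.1) holds for some $\delta>0$. It therefore suffices to prove the last assertion of the theorem.

Let $N$ be a large integer. Put
$$\alpha=\min\Big(\frac{c_2}2,\frac1{4C}\Big),\qquad X=N^{\alpha/C_1},\qquad H=\frac{N^{1-\alpha}}8.$$
By Theorem 3 there are positive integers $M,q\le N^\alpha$ such that $M+qt\in\Sigma_{h_1}$ for $0\le t\le X^{c_1}$.

We first lengthen this progression. Fix $g>1$ in $S$, and let $T$ be the largest power of $g$ not exceeding $X^{c_1}$. Then $T\in S$ and $T\ge X^{c_1/2}\ge 2$. Let $\ell$ be the largest integer such that
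$$M':=M(1+T+\dots+T^{\ell-1})\le N/4.$$
We have $1\le\ell\le1+2C_1/(c_1\alpha)$. By maximality $2MT^\ell>N/4$, and so $T^\ell>H$. Writing $t=\sum_{i<\ell}t_iT^i$ in base $T$, we find that
$$M'+qt=\sum_{i<\ell}T^i(M+qt_i)\in\Sigma_{\ell h_1}\quad\text{for all integers }0\le t\le H.\tag{5.1}$$

Next we apply Theorem 4 with $x=N-M'-H/2$, which lies in $[N/2,N]$. Since $N^{1-c_2}\le H/4$, we obtain $a\in\Sigma_{h_2}$ with
$$H/4\le N-M'-a\le3H/4.$$

Finally, by (1.2) there is $b\in\Sigma_h$ with $b\equiv N-M'-a\pmod q$ and $b\ll q^C\le N^{1/4}$. Since $H\ge N^{3/4}/8$, we have $0\le b\le H/4$. Therefore
$$N=a+b+(M'+qt)$$
for some integer $0\le t\le H$. By (5.1), $N\in\Sigma_{h+h_2+\ell h_1}$. The quantity $h_2+\ell h_1$ is bounded in terms of $\delta$ and $C$, as required. ∎

*Proof of Theorem 1.* Let $D$ be as in Theorem 5. Let $h_0$ be the least integer such that $\Sigma_{h_0}$ meets every class modulo $D$. Then $h_0\le\Gamma(S)$, and $h_0<D$ because $1\in S$. Fix one element of $\Sigma_{h_0}$ in each class modulo $D$.

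Let $c\bmod q$ be any residue class, and let $r$ be given by Theorem 5. Let $w$ be our fixed element congruent to $c-r$ modulo $D$. By Theorem 5, the class $c-w\bmod q$ contains an element of $\Sigma_{h_3}$ of size $O(q^{C_3})$. Hence (1.2) holds with $h=h_0+h_3$ and $C=C_3$.

Theorem 2 now gives $G(S)\le h_0+h(\delta)$, where $h(\delta)=h_3+h'$ depends only on $\delta$. Thus $G(S)$ is finite and at most $\Gamma(S)+h(\delta)$. The remaining assertions follow from (1). ∎

*Proof of Corollary 1.* Let $S$ be the semigroup of $\mathcal P$-integers. The $k$-th powers of its elements form a semigroup $S'$ generated by the pairwise coprime numbers $p^k$, and $\delta(S')=\delta(S)/k$. So (a) and (b) are equivalent by Theorem 1. The equivalence of (b) and (c) is contained in Lemma 4.2. ∎

*Proof of Corollary 2.* Modulo an odd prime power, every class is both a sum of two units and a sum of three units. Modulo a power of $2$, every even class is a sum of two units and every odd class is a sum of three. By the Chinese remainder theorem $\Gamma(S)\le3$, and Theorem 1 applies. ∎
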